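\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\lo}{\underline r}
\newcommand{\hi}{\overline r}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\title[Branch points lie on finitely many Lipschitz graphs]{Branch Points of Two-Phase Minimizers Lie on Finitely Many Lipschitz Graphs}
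\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in every dimension, the branch points of a minimizer of the two-phase Alt-Caffarelli-Friedman functional are locally contained in finitely many Lipschitz graphs of codimension two. This was conjectured by David, Engelstein, Smit Vega Garcia and Toro. The same conclusion holds for the free boundary in the Signorini problem, for which only countable coverings were known. The proof does not need uniqueness of blow-ups. It rests on strong unique continuation at branch points and on a Liouville theorem for differences of solutions.
\end{abstract}

\section{Introduction}\label{s:intro}

The subject of this paper is the set along which the two free boundaries of a two-phase minimizer come apart. We show that this set is locally contained in finitely many Lipschitz graphs of codimension two, in every dimension. This settles Conjecture 1.4 of David, Engelstein, Smit Vega Garcia and Toro \cite{DESVGT}.

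Fix an open set $\Omega\subset\R^n$ and constants $\lambda_\pm>0$. The energy of Alt, Caffarelli and Friedman \cite{ACF} is
\begin{equation}\label{e:ACF}
J_\Omega(u)=\int_\Omega|\nabla u|^2+\lambda_+^2|\{u>0\}\cap\Omega|+\lambda_-^2|\{u<0\}\cap\Omega|,
\end{equation}
and $u$ is a \emph{local minimizer} if no compactly supported perturbation lowers it. The free boundaries are $\Gamma^\pm=\Omega\cap\partial\{\pm u>0\}$. The two-phase, one-phase and \emph{branch points} are
\[
\Gamma_{\rm TP}=\Gamma^+\cap\Gamma^-,\qquad \Gamma_{\rm OP}=(\Gamma^+\cup\Gamma^-)\setminus\Gamma_{\rm TP},\qquad \Gamma_{\rm BP}=\Gamma_{\rm TP}\cap\overline{\Gamma_{\rm OP}}.
\]
The regularity of each free boundary is due to De Philippis, Spolaor and Velichkov, after work of Spolaor and Velichkov \cite{SV} in the plane.

\begin{theorem}[\cite{DSV}]\label{t:DSV}
Near a two-phase point of a local minimizer, $\{u>0\}$ and $\{u<0\}$ are the regions above and below two ordered $C^{1,\alpha}$ graphs, for some $\alpha>0$. The functions $u^\pm=\max(\pm u,0)$ are harmonic in these regions and $C^{1,\alpha}$ up to the graphs, and
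\begin{equation}\label{e:EL}
|\nabla u^\pm|=\lambda_\pm\ \text{ on }\Gamma^\pm\cap\Gamma_{\rm OP},\qquad
|\nabla u^+|^2-\lambda_+^2=|\nabla u^-|^2-\lambda_-^2\ge0\ \text{ on }\Gamma_{\rm TP}.
\end{equation}
\end{theorem}

Two $C^{1,\alpha}$ graphs can touch along any closed set, so this does not constrain $\Gamma_{\rm BP}$. It is shown in \cite{DESVGT} that minimizers can have interior branch points, and that any compact nowhere dense subset of a hyperplane is the branch set of an almost-minimizer. For minimizers, those authors conjectured a local covering by finitely many Lipschitz submanifolds of dimension $n-2$. We prove this with the strongest meaning of ``Lipschitz submanifold''.

\begin{theorem}[Main Theorem]\label{t:main}
Let $n\ge2$, $\lambda_\pm>0$, and let $u$ be a local minimizer of \eqref{e:ACF}. For every $\Omega'\subset\subset\Omega$, the set $\Gamma_{\rm BP}\cap\Omega'$ is contained in a finite union of sets each of which is, in suitable orthonormal coordinates, the graph of a Lipschitz map from $\R^{n-2}$ to $\R^2$.
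\end{theorem}

In particular, $\Gamma_{\rm BP}\cap\Omega'$ is $(n-2)$-rectifiable, its $r$-neighborhood has volume $O(r^2)$, and its $\mathcal H^{n-2}$ measure in any ball of radius $r$ is at most $Cr^{n-2}$. The theorem is stronger than these consequences. For instance, a chord-arc curve whose tangents take every direction on every subarc is not contained in finitely many Lipschitz graphs.

The linearization of \eqref{e:EL} at a branch point is the Signorini problem,
\begin{equation}\label{e:sig}
\Delta w=0\ \text{ in }\{y_n>0\},\qquad w\ge0,\quad \partial_nw\le0,\quad w\,\partial_nw=0\ \text{ on }\{y_n=0\}.
\end{equation}
To our knowledge the conclusion is new for this problem as well.

\begin{theorem}\label{t:sig}
Let $w\not\equiv0$ solve \eqref{e:sig} in a half ball of $\R^n$. The set $\{y_n=w=\partial_nw=0\}$, which contains the free boundary, is locally contained in finitely many $(n-2)$-dimensional Lipschitz graphs.
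\end{theorem}

\subsection{Comparison with other work}
For $n=2$, Theorem \ref{t:main} says that branch points are isolated. This was proved by complex methods, for symmetric solutions in \cite{DSV2} and in general by Ferreri, Spolaor and Velichkov \cite{FSV26}. The latter paper also shows that the statement fails for solutions with $C^\infty$ weights $\lambda_\pm$. For $n\ge3$, the same authors \cite{FSV24} proved that the branch set has Hausdorff dimension at most $n-2$ under an analytic separation condition. We know of no bound in the literature for general minimizers when $n\ge3$.

For the Signorini problem, Focardi and Spadaro \cite{FS} proved that the free boundary is countably $(n-2)$-rectifiable, with locally finite Minkowski content. Coverings of parts of it by countably many $C^1$ or smoother manifolds are given in \cite{GP,CSV,SY23,FrSe}. These rely on the classification of particular blow-ups. In general the blow-ups are not classified, and their degrees need not be those seen in the plane \cite{FrSa25}.

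\begin{remark}
We use only the conclusions of Theorem \ref{t:DSV}. So Theorem \ref{t:main} also holds for critical points with that regularity, such as those of \cite{DSV2} and the odd reflections of the solutions studied in \cite{CLS}. The number of graphs and their Lipschitz constants come from a compactness argument, and we have no effective bound for them.
\end{remark}

\subsection{Outline of the proof}
In Section \ref{s:hodo} we apply the hodograph transform of Kinderlehrer and Nirenberg \cite{KN}, and measure the distance from $u$ to solutions that do not branch. These play the role of Almgren's center manifold \cite{Alm}. In Section \ref{s:order} we prove that this distance vanishes to finite order at a branch point. The test function used there is a curved version of the homogeneous ones with which Franceschini and Savin \cite{FrSa24} excluded the degrees in $(2k,2k+1)$ for \eqref{e:sig}.

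As in the quantitative stratification of Cheeger and Naber \cite{CN}, each point then has a bounded number of \emph{transition scales}, separated by long ranges of scales that we call \emph{necks}. The danger is that the directions in which the branch set lies might rotate slowly along a neck. We rule this out by comparing the solution at two different points. The key fact, proved in Section \ref{s:liouville}, is that the growth rate of a difference of two solutions of \eqref{e:sig} can cross an integer in only one direction. In Section \ref{s:necks} we combine it with three-annulus arguments in the spirit of Simon \cite{Sim}. In Section \ref{s:color} we color the points according to what is seen at their transition scales, and show that each color lies on one graph. Two computations are left to the Appendix.

\section{The Hodograph Transform and Blow-Ups}\label{s:hodo}

Set $m=n-1$, write $y=(x,y_n)$, and identify $\R^m$ with the thin space $\{y_n=0\}$. For $x\in\R^m$, let $B'_r(x)$ and $B_r^+(x)$ be the parts of the ball $B_r(x)$ in and above the thin space. If $Z$ is defined off the thin space, $Z_\pm$ are its traces from above and below, and $[Z]=Z_+-Z_-$. Gradients and Sobolev spaces refer to the two sides separately. We put $\lambda=\lambda_\pm$ on $\{\pm y_n>0\}$. All constants may depend on $n$ and $\lambda_\pm$.

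Let $0$ be a branch point and $U=u^+/\lambda_+-u^-/\lambda_-$. By \eqref{e:EL} we can choose coordinates $(x,t)$ in which $\nabla U(0)=e_n$ from both phases. For $y_n\ne0$ define the \emph{hodograph transform} $v$ of $U$ by
\begin{equation}\label{e:hodo}
U\big(x,y_n+v(x,y_n)\big)=y_n .
\end{equation}
Then $\Gamma^\pm$ is the graph of $v_\pm$. Harmonicity of $U$ is equivalent to $\dv a(\nabla v)=0$, where
\begin{equation}\label{e:a}
a(p)=\nabla_p\,\frac{|p|^2}{2(1+p_n)}=p+O(|p|^2),\qquad\text{and}\qquad a_n(\nabla v)=\tfrac12\big(1-|\nabla U|^2\big).
\end{equation}
Thus $v$ is a solution in the following sense.

\begin{definition}
Let $a$ be as in \eqref{e:a}, or let $a(p)=p$. A \emph{solution} in a ball centered on $\R^m$ is a function $v$ with small gradient, of class $C^{1,\alpha}$ on each closed half, such that $\dv a(\nabla v)=0$ off the thin space and, on the thin space,
\[
g:=[v]\ge0,\qquad \sigma:=-\lambda_+^2a_n(\nabla v)_+=-\lambda_-^2a_n(\nabla v)_-\ge0,\qquad g\sigma=0 .
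\]
We set $S=\{g=\sigma=0\}$ and $\omega(x,r)=r^{-n}\int_{B_r'(x)}(g+r\sigma)$.
\end{definition}

Solutions are preserved by horizontal translations, by adding constants, and by the scaling $v\mapsto v(r\,\cdot)/r$, which also preserves $\omega$. Our main results follow from two theorems.

\begin{theorem}\label{t:order}
Let $n\ge3$, let $a$ be as in \eqref{e:a}, and let $v$ be a solution with $0\in S$ and $\nabla v(0)=0$. If $\omega(0,r)=O(r^N)$ for every $N$, then $g=\sigma=0$ near $0$.
\end{theorem}

\begin{theorem}\label{t:cover}
Let $n\ge3$ and let $v$ be a solution with $0\in S$ and $\nabla v(0)=0$. Suppose that $\omega(0,r)$ is not $O(r^N)$ for some $N$. Then a neighborhood of $0$ in $S$ is contained in finitely many Lipschitz graphs over hyperplanes of $\R^m$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:sig}, assuming Theorems \ref{t:order} and \ref{t:cover}]
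Let $n\ge3$. A branch point is a limit of points where $g>0$, so it projects to a point of $S$ near which $g\not\equiv0$. By the two theorems, $S$ is covered near $0$ by finitely many Lipschitz graphs. Lifting them by a Lipschitz extension of $v_+$ covers $\Gamma_{\rm BP}$ near $0$. As $\Gamma_{\rm BP}$ is closed in $\Omega$, Theorem \ref{t:main} follows by compactness.

For Theorem \ref{t:sig} take $a(p)=p$, $\lambda_\pm=1$, and let $v$ be the odd reflection of $w$. It is $C^{1,1/2}$ on each side \cite{AC}, and $\nabla v=0$ on $S$. By Almgren's monotonicity formula \cite{ACS}, $w$ vanishes to finite order and has nonzero blow-ups. Their Cauchy data are nonzero, so $\omega$ vanishes to finite order too.

If $n=2$, add a dummy variable. Then $S\times\R$ has finite length near $0$, so $S$ is finite near $0$.
\end{proof}

From now on $n\ge3$.

\subsection{Global solutions of the Signorini problem}
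For a function on the upper half space, let $\|w\|_{z,s}^2=\fint_{B_s^+(z)}w^2$ and $\|w\|_s=\|w\|_{0,s}$. A \emph{profile} is a nonzero global solution of \eqref{e:sig} with polynomial growth. Let $\mathcal A$ be the set of degrees of homogeneous profiles. We use the following known facts.
\begin{enumerate}[(F1)]
\item (\cite{AC,ACS,PSU}) A profile has frequencies $\cN(w,z)\le\cN(w,\infty)$ in $\mathcal A$, for each $z\in\R^m$, and
\[
(s/s')^{\cN(w,\infty)}\le\|w\|_{z,s}/\|w\|_{z,s'}\le(s/s')^{\cN(w,z)}\qquad\text{for }s\le s'.
\]
They are equal if and only if $w$ is homogeneous about $z$. The functions $w(z+s\,\cdot)/\|w\|_{z,s}$ are precompact in $C^1_\loc$. Their limits as $s\to0$ and $s\to\infty$ are homogeneous profiles of degrees $\cN(w,z)$ and $\cN(w,\infty)$. These numbers are also the limits of $\log\|w\|_{z,s}/\log s$.
\item (\cite{CSV,SY22}; see the introduction of \cite{SY23}) Every positive integer is an isolated point of $\mathcal A$.
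\item (\cite{GP,FRS}) A homogeneous profile of even degree is a harmonic polynomial even in $y_n$. One of odd degree is a harmonic polynomial odd in $y_n$.
\item (\cite{PSU}) In two dimensions, a homogeneous profile of positive degree has degree in $\frac12\mathbb Z$, and its gradient does not vanish away from the origin.
\end{enumerate}
Let $\cK$ be the class of functions $D$, locally $W^{1,2}$ up to the thin space and harmonic in $\{y_n>0\}$, such that
\begin{equation}\label{e:K}
\int_{\{y_n>0\}}\nabla D\cdot\nabla(\zeta^2D)\le0\qquad\text{for all }\zeta\in C_c^\infty(\R^n).
\end{equation}
It contains the difference of any two global solutions of \eqref{e:sig}. Its elements satisfy the Caccioppoli inequality, so it is closed under $L^2_\loc$ limits. An element of $\cK$ is determined by its Cauchy data $(D,\partial_nD)$ on $\R^m$.

\subsection{The excess}
If $Z$ is defined on both sides and $Z^*(y)=Z(x,-y_n)$, define on $\{y_n>0\}$
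\[
Z_{\rm e}=\frac{\lambda_+^2Z+\lambda_-^2Z^*}{\lambda_+^2+\lambda_-^2},\qquad Z_{\rm o}=Z-Z^*,\qquad\text{and let}\quad c_\lambda=\frac{\lambda_+^2\lambda_-^2}{\lambda_+^2+\lambda_-^2}.
\]
These even and odd parts are orthogonal for the weight $\lambda^2$, in $L^2$ and in energy. We set
\[
\|Z\|_{x,r}^2=\frac1{c_\lambda|B_r^+|}\int_{B_r(x)}\lambda^2Z^2=c\,\|Z_{\rm e}\|^2_{x,r}+\|Z_{\rm o}\|_{x,r}^2 .
\]

Fix an integer $M\ge1$, on which constants may depend. Let $\cP$ be the space of polynomials on $\R^m$ of degree at most $M$. Put $|q|_{x,r}=\sup_{B_r'(x)}|\nabla q|$ and $|q|=|q|_{0,1}$, and let $\hat q$ be the even harmonic extension of $q$. The Cauchy-Kovalevskaya theorem gives an analytic $h=h[q]$ with $\dv a(\nabla h)=0$, and with $h=q$ and $a_n(\nabla h)=0$ on $\R^m$. This is a solution with $g=\sigma=0$. By scaling, it exists on any given ball $B_L$ once $|q|$ is small, and it depends analytically on $q$. Hence, in $C^1(B_L)$,
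\begin{equation}\label{e:CK}
\begin{gathered}
h[q+p]-h[q]=\hat p+O\big((|q|+|p|)|p|\big),\\
h[q+p]-h[q]-h[q'+p]+h[q']=O\big(|p|\,|q-q'|\big).
\end{gathered}
\end{equation}
Fix $\kappa_0$ so small that, for $|q|,|q'|\le\kappa_0$, these functions exist on $B_2$ and $\|h[q]-h[q']\|_{0,1}\simeq\sup_{B_1'}|q-q'|$. The \emph{excess} is
\[
E(x,r)=\min\big\{\|v-h[q]\|_{x,r}\ :\ q\in\cP,\ |q|_{x,r}\le\kappa_0\big\}.
\]
If $B_{r'}(x')\subset B_r(x)$, then $E(x',r')\le(r/r')^{n/2}E(x,r)$. We say that $v$ is \emph{$\kappa$-flat} in $B_r(x)$ if $|\nabla v|\le\kappa$ and $g\le\kappa r$ there. In that case $E(x,r)\le C\kappa r$, and minimizers satisfy $|q|_{x,r}\le C\kappa$.

Consider two solutions $v,\tilde v$ at unit scale and two polynomials $q,\tilde q$, all with gradients at most $\kappa$. Put $z=v-h[q]$, $\tilde z=\tilde v-h[\tilde q]$ and $Z=z-\tilde z$. The field $\mathbf A=a(\nabla v)-a(\nabla h[q])-a(\nabla\tilde v)+a(\nabla h[\tilde q])$ satisfies
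\begin{equation}\label{e:pair}
|\mathbf A-\nabla Z|\le C\kappa|\nabla Z|+C|q-\tilde q|\,|\nabla z|,\qquad
\int\lambda^2\mathbf A\cdot\nabla\zeta=\int_{\R^m}(\sigma-\tilde\sigma)[\zeta]
\end{equation}
for compactly supported $\zeta\in W^{1,2}$. Take $\zeta=\chi^2Z$. Since $(\sigma-\tilde\sigma)(g-\tilde g)=-(\sigma\tilde g+\tilde\sigma g)$, we get
\begin{equation}\label{e:cacc}
\int\chi^2|\nabla Z|^2+\int_{\R^m}\chi^2(\sigma\tilde g+\tilde\sigma g)\le C\int|\nabla\chi|^2Z^2+C|q-\tilde q|^2\int\chi^2|\nabla z|^2 .
\end{equation}
The case $\tilde v=h[q]$, $\tilde q=q$ gives, with the trace inequality and \eqref{e:pair},
\begin{equation}\label{e:cacc1}
r\|\nabla z\|_{x,r/2}+r\,\omega(x,r/2)\le C\|z\|_{x,r}.
\end{equation}

\begin{lemma}\label{l:lin}
Let $v_i,\tilde v_i$ be solutions on balls exhausting $\R^n$, with gradients tending to $0$ locally uniformly. Let $|q_i|,|\tilde q_i|\to0$ and $d_i>0$. Suppose that $Z_i/d_i$ is bounded in $L^2_\loc$ and that $|q_i-\tilde q_i|z_i/d_i\to0$ in $L^2_\loc$. Then a subsequence of $Z_i/d_i$ converges in $L^2_\loc$, and weakly in $W^{1,2}_\loc$, to some $Z$. The even reflection of $Z_{\rm e}$ is harmonic, $D=Z_{\rm o}$ lies in $\cK$, and
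\begin{equation}\label{e:data}
(g_i-\tilde g_i)/d_i\rightharpoonup D\ \text{ in }W^{1/2,2}_\loc,\qquad(\sigma_i-\tilde\sigma_i)/d_i\rightharpoonup-c_\lambda\partial_nD\ \text{ in }W^{-1/2,2}_\loc .
\end{equation}
If $\tilde v_i=h[q_i]$ and $\tilde q_i=q_i$, then all these convergences are strong and $D$ solves \eqref{e:sig}.
\end{lemma}

\begin{proof}
Compactness follows from \eqref{e:cacc} and \eqref{e:cacc1}. By \eqref{e:pair}, $(\mathbf A_i-\nabla Z_i)/d_i\to0$ in $L^2_\loc$. Test functions with $\zeta_{\rm o}=0$ give the equation for $Z_{\rm e}$. Those with $\zeta_{\rm e}=0$ give the harmonicity of $D$ and \eqref{e:data}. The inequality $\int\lambda^2\mathbf A_i\cdot\nabla(\chi^2Z_i)\le0$, for even $\chi$, gives \eqref{e:K} by lower semicontinuity.

In the last case this inequality is an equality. Also $D\ge0$ and $\partial_nD\le0$ on $\R^m$, which gives the reverse of \eqref{e:K}. So no energy is lost in the limit, and $D\,\partial_nD=0$.
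\end{proof}

\begin{lemma}\label{l:blow}
Let $v_i$ be as in Lemma \ref{l:lin}, with $g_i\to0$ locally uniformly and with excess $E_i$. Suppose that $\eps_i=E_i(0,1)>0$ is attained at $q_i$, and that $\limsup_iE_i(0,s)/\eps_i\le Cs^M$ for all $s\ge1$. Then a subsequence of $(v_i-h[q_i])/\eps_i$ converges strongly in $W^{1,2}_\loc$. The limit has zero even part, its odd part $w$ is a profile, and
\[
E_i(x_i,s)/\eps_i\to\|w\|_{x,s}\qquad\text{whenever }x_i\to x\text{ and }s>0.
\]
\end{lemma}

\begin{proof}
By the triangle inequality and \eqref{e:CK}, a minimizer for $E_i(x_i,s)$ differs from $q_i$ by $O(\eps_i)$. So the quotients are bounded in $L^2_\loc$, and Lemma \ref{l:lin} gives a limit $Z$. For the same reason, $E_i(x_i,s)/\eps_i\to\min_{p\in\cP}\|Z-\hat p\|_{x,s}$. By the growth bound, $Z_{\rm e}$ has no homogeneous components of degree above $M$, so this minimum is $\|Z_{\rm o}\|_{x,s}$. Finally $\|Z\|_{0,1}=1=\|Z_{\rm o}\|_{0,1}$, so $Z_{\rm e}=0$.
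\end{proof}

\section{Finite Order of Vanishing}\label{s:order}

In this section we prove Theorem \ref{t:order}. Here $a$ is as in \eqref{e:a} and $M=9n+30$. Given a solution $v$, define $U$ by \eqref{e:hodo} and by $U=0$ between the graphs of $v_\pm$. Formula \eqref{e:hodo} also pairs harmonic functions $H$ close to $t$ with solutions $h$ of $\dv a(\nabla h)=0$ that are smooth across the thin space.

We first show that $U$ is nearly harmonic when $\omega$ is small.

\begin{lemma}\label{l:harm}
For each small $\delta>0$ there is $\kappa>0$ with the following property. If $|\nabla v|\le\kappa$ in $B_1$, $v_+(0)=0$ and $\omega(0,1)\le\eps\le\kappa$, then there is a harmonic function $H$ in $B_{1-\delta}$, with transform $h$, such that
\[
\|U-H\|_{L^1(B_{1-\delta})}+\|\nabla(v-h)\|_{L^2(B_{1-\delta})}\le\eps^{9/10}.
\]
\end{lemma}

\begin{proof}
We claim that there are $\kappa_1$ and $C$ such that, if $s\le1$, $|\nabla v|\le\kappa_1$ and $g\le\kappa_1s$ in $B_1$, then
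\begin{equation}\label{e:decay}
E(0,s)\le C\big(s^M+s^{-m}\omega(0,1)\big).
\end{equation}
Otherwise take counterexamples $v_i,s_i$ with $\kappa_1=1/i$ and $C=i$. Let $r_i\in[s_i,1]$ maximize $r^{-M}E_i(0,r)$ up to a factor $2$. Then $r_i\to0$ and $r_i^{-m}\omega_i(0,1)=o(E_i(0,r_i))$. Lemma \ref{l:blow} at scale $r_i$ yields a profile with zero Cauchy data, which is absurd.

Let $s=\eps^{1/(M+m)}$. Since $g$ is Lipschitz, $g\le C\eps^{1/n}=o(s)$. Apply \eqref{e:decay} in balls of radius $\delta/4$, and then \eqref{e:cacc1}. On each ball $B$ of radius $4s$ centered in $B_{1-\delta/2}$ we get a smooth solution $h_B$ with
\[
\fint_B|v-h_B|^2+s^2|\nabla(v-h_B)|^2\le C_\delta s^{2M}.
\]
(If $B$ misses the thin space, take $h_B=v$.) Let $H_B$ be the corresponding harmonic function. On a vertical line, $\int|U-H_B|\,dt$ and $\int|v-h_B|\,dy_n$ both measure the area between the same two monotone curves. So $\fint|U-H_B|\le C_\delta s^M$ on the corresponding ball of radius $3s$.

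Let $U_s$ be a radial mollification of $U$ at scale $s$. By the mean value property, $|U_s-H_B|+s^2|\Delta U_s|\le C_\delta s^M$ on the ball of radius $2s$. Subtracting the Newton potential of $\Delta U_s$ gives a harmonic $H$ on $B_{1-2\delta/3}$ with $|H-H_B|\le C_\delta s^{M-2}$ on these balls. Hence $|\nabla(h-h_B)|\le C_\delta s^{M-3}$ on slightly smaller ones. Summing over a cover bounds both norms by $C_\delta s^{M-3}$. This suffices, because $(M-3)/(M+m)>9/10$.
\end{proof}

The next lemma provides a test function that sees $g$ and $\sigma$ with the same sign. It is proved in Section \ref{ss:test}.

\begin{lemma}\label{l:test}
There is a dimensional constant $C_0$ such that for each small $\delta>0$ there are $\kappa,\mu_0>0$ with the following property. Let $H$ be harmonic in $B_1$, with $\|H-t\|_{L^1(B_1)}\le\kappa$ and transform $h$. Let $0<r_0<1/2$, and let $\mu\ge\mu_0$ satisfy $\mu-m\in2\mathbb N+\frac32$. Then there is a function $\psi$, of class $C^1$ on each closed half of $B_{1-3\delta}$, such that:
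\begin{enumerate}[(i)]
\item $\dv(Da(\nabla h)\nabla\psi)=0$ off the thin space, and $T=-e_n\cdot Da(\nabla h)\nabla\psi$ has the same trace from both sides;
\item $|\psi|+|\nabla\psi|$ is at most $((1+C_0\delta)/|y|)^{\mu+2}$ for $|y|\ge r_0$, and at most $(C_0/r_0)^{\mu+2}$ for $|y|\le r_0$;
\item $\psi_+$, $-\psi_-$ and $-T$ are at least $\frac14|x|^{-\mu}$ for $r_0\le|x|\le1-3\delta$;
\item $\big|\int_{\R^m}\chi\,a_n(\nabla h)[\psi]\big|\le(1+C_0\delta)^\mu$ whenever $\mathbf 1_{B_{1-4\delta}}\le\chi\le\mathbf 1_{B_{1-3\delta}}$.
\end{enumerate}
\end{lemma}

With it we can improve a high order of vanishing by a fixed factor, while losing only a little in the radius.

\begin{proposition}\label{p:improve}
There is $r_*\in(0,1/4)$ such that for each $\delta>0$ there are $\kappa,N_0>0$ with the following property. Suppose that $|\nabla v|\le\kappa$ in $B_1$, $N\ge N_0$, $0<r_0\le r_*$, and
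\[
\omega(0,r)\le r^N\ \text{ for }r_0\le r\le1,\qquad\omega(0,r_0)\le r_0^{2N}.
\]
Then $\omega(0,r)\le((1+\delta)r)^{5N/4}$ for $r_0\le r\le1$.
\end{proposition}

\begin{proof}
We may assume $v_+(0)=0$. Write $X\lesssim Y$ if $X\le(1+C\delta)^NY$ for $N\ge N_0(\delta)$, with $C$ independent of $\delta$. It suffices to prove $\omega(0,r)\lesssim r^{5N/4}$ for small $\delta$.

\emph{Step 1: one harmonic approximation for all radii.} Let $R_l=(1-\delta)^l$, and let $l_*$ be the last index with $R_{l_*}\ge r_0$. For $1\le l\le l_*$, Lemma \ref{l:harm} in $B_{R_l}$ gives $H_l$ and $h_l$ on $B_{R_{l+1}}$, with errors at most $R_l^{9N/10}$. Put $H_0=t$ and $G_l=H_{l+1}-H_l$. Let $\Pi$ denote the Taylor polynomial of degree $\lfloor4N/5\rfloor$ at $0$, and set $H=t+\sum_{l<l_*}\Pi G_l$. Then
\[
H_l-H=\sum_{l'<l}(G_{l'}-\Pi G_{l'})-\sum_{l'\ge l}\Pi G_{l'} .
\]
The part of $G_{l'}$ of degree $p$ is at most $C(1+p)^nR_{l'+2}^{-n-p}R_{l'}^{9N/10}|X|^p$ at a point $X$. On $B_{R_{l+2}}$, degrees near $4N/5$ therefore dominate the bound in both sums, and
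\[
|H_l-H|\le C_\delta N^{n+1}R_l^{4N/5-1}\sum_{l'}R_{l'}^{N/10-n}\le C_\delta N^{n+1}R_l^{4N/5-1}.
\]
For $l=1$ this shows that $\|H-t\|_{L^1(B_{R_3})}\le C\kappa$. Let $h$ be the transform of $H$ and $z=v-h$. For general $l$, interior estimates for $H_l-H$ give
\begin{equation}\label{e:zsmall}
\|\nabla z\|^2_{L^2(B_r)}\lesssim r^{3N/2}\qquad\text{for }r_0\le r\le R_4 .
\end{equation}

\emph{Step 2: testing.} Choose an admissible $\mu\in[5N/4+n,5N/4+n+2]$. Take $\psi$ and a smooth $\chi$ from Lemma \ref{l:test}, applied in $B_{R_3}$ with inner radius $r_0$. The dilation only costs factors $(1+C\delta)^N$. Subtract the equations of $v$ and $h$, and test with $\zeta=\chi\psi$:
\[
\int Da(\nabla h)\nabla z\cdot\nabla\zeta=\int_{\R^m}\sigma\Big(\frac{\zeta_+}{\lambda_+^2}-\frac{\zeta_-}{\lambda_-^2}\Big)+\int_{\R^m}a_n(\nabla h)[\zeta]+O\Big(\int|\nabla z|^2|\nabla\zeta|\Big).
\]
By (i), the left side is $\int_{\R^m}\chi gT$ plus terms supported where $\nabla\chi\ne0$. These terms are $\lesssim1$ by (ii). The second term on the right is $\lesssim1$ by (iv). By (ii) and \eqref{e:zsmall}, the last term is
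\[
\lesssim\sum_lR_l^{3N/2-\mu-2}+r_0^{3N/2}(C_0/r_0)^{\mu+2}\lesssim1,
\]
provided $r_*$ is small in terms of $C_0$. Likewise, the contribution of $g$ and $\sigma$ in $B'_{r_0}$ is at most $Cr_0^{2N}(C_0/r_0)^{\mu+2}\lesssim1$. By (iii) we are left with
\[
\int_{r_0\le|x|\le1-C\delta}(g+\sigma)|x|^{-\mu}\,dx\lesssim1 .
\]
This gives the conclusion for $r\le1-C\delta$. For larger $r$ it follows from $\omega(0,r)\le1$.
\end{proof}

\begin{lemma}\label{l:three}
There are $\kappa,c_1,F_0>0$ such that, if $|\nabla v|\le\kappa$ in $B_4$ and $\omega(0,3)\le\exp(-F)$ with $F\ge F_0$, then $\omega(0,7/2)\le\exp(-c_1F)$.
\end{lemma}

\begin{proof}
Fix $L\ge100$ with $1.04^L\ge2L\log(1/r_*)$, and let $\delta=1/(100L)$. Let $F_1$ be large in terms of $L$. Let $\kappa\le\exp(-F_1)$ be small enough for Proposition \ref{p:improve}. For $x\in B_4'$ put
\[
d(x)=4-|x|,\qquad f(x)=\max\{F_1,-\log\omega(x,\delta d(x))\},\qquad\tau=\inf f/d^L>0 .
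\]
It suffices to show that $\tau\ge cF$, since the lemma then follows by covering $B'_{7/2}$. We may assume $\tau<\infty$. Choose $x_*$ with $f_*=f(x_*)\le1.01\,\tau d_*^L$, where $d_*=d(x_*)$. If $d_*\ge3/2$, then $f_*\ge F-C$ and we are done.

Suppose that $d_*<3/2$. Let $\theta=1-1/L$, and let $x_1\in[0,x_*]$ be at distance $\theta d_*$ from $x_*$. For $r\le1$ and $x\in B'_{rd_*}(x_1)$,
\[
f(x)\ge f_*(1+\theta-r)^L/1.01\ge f_*/4 .
\]
In particular $f(x_1)>F_1$, so $g\le C\exp(-F_1)d_*$ somewhere near $x_1$. By the choice of $\kappa$, it follows that $\omega(x,\delta d(x))\le C\exp(-f(x))$ throughout $B'_{d_*}(x_1)$, even where $f(x)=F_1$. Covering by a bounded number of balls, and using that $f_*\ge F_1$ is large, we get
\[
\omega(x_1,rd_*)\le\exp\big(-0.98f_*(1+\theta-r)^L\big)\qquad\text{for }r_*\le r\le1 .
\]
If $r\ge0.95$, then $(1+\theta-r)^L\ge L(1-r)\ge0.95L\log(1/r)$. If $r\le0.95$, then $(1+\theta-r)^L\ge2L\log(1/r_*)$. So Proposition \ref{p:improve} applies in $B_{d_*}(x_1)$, with $N=0.9Lf_*$ and $r_0=r_*$. It gives
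\[
\omega(x_*,\delta d_*)\le C\big((1+\delta)(\theta+\delta)\big)^{5N/4}\le C\exp(-1.09f_*)<\exp(-f_*).
\]
This contradicts the definition of $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:order}]
Put $F(r)=-\log\omega(0,r)$ and fix $\delta>0$. For small $R_0$ we have $|\nabla v|\le\kappa$ in $B_{R_0}$ and $\omega(0,r)\le(r/R_0)^{N_0}$ for $r\le R_0$. The inner hypothesis of Proposition \ref{p:improve} holds for every $N$ once $r_0$ is small enough. So we may let $r_0\to0$ and iterate. This gives $\omega(0,r)\le(r/R_l)^{N_l}$ for $r\le R_l$, where $R_l=(1+\delta)^{-l}R_0$ and $N_l=(5/4)^lN_0$. Thus $F(R_l/3)\ge N_l$. As $\delta$ is arbitrary, for every $K$ there are arbitrarily small $r$ with $F(r)\ge r^{-K}$.

By Lemma \ref{l:three}, there is $r_1>0$ such that $F(7r/6)\ge c_1F(r)$ whenever $r\le r_1$ and $F(r)\ge F_0$. Take $K$ large in terms of $c_1$, and iterate from such an $r$ until the radius first exceeds $r_1$. The value of $F$ stays above $r^{-K/2}$. Letting $r\to0$ gives $\omega(0,r_1)=0$.
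\end{proof}

\section{A Liouville Theorem for Differences}\label{s:liouville}

A function in $\cK$ may be thought of as solving a Robin problem with an arbitrary nonnegative coefficient. Such functions have no monotone frequency in general. The following substitute holds at integer growth rates.

\begin{lemma}\label{l:liouville}
Let $k\ge0$ be an integer, and let $D\in\cK$ satisfy $\|D\|_s\le Cs^k$ for all $s>0$. Then every limit of $s^{-k}D(s\,\cdot)$, as $s\to0$ or $s\to\infty$, is a harmonic polynomial. If all these limits vanish, then $D=0$.
\end{lemma}

\begin{proof}
Use the variables $t=\log|y|$ and $\theta=y/|y|\in\mathbb S^+$, the upper hemisphere. Put $\varkappa(z)=z(z+n-2)$, $b=k+\frac{n-2}2$ and $V=\exp(-kt)D$. Then $V$ is bounded in $W^{1,2}$ on cylinders of unit length, and
\[
\mathcal LV:=V_{tt}+2bV_t+\Delta_\theta V+\varkappa(k)V=0 .
\]
Let $\chi\in C_c^\infty(\R)$, $\Phi=\chi V$ and $f=\mathcal L\Phi=2\chi'V_t+(\chi''+2b\chi')V$. Inequality \eqref{e:K} with $\zeta=\chi\exp(-bt)$ reads
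\begin{equation}\label{e:Q}
Q(\Phi):=\iint\Phi_t^2+|\nabla_\theta\Phi|^2-\varkappa(k)\Phi^2\le\iint(\chi'^2-2b\chi\chi')V^2 .
\end{equation}
Take the Fourier transform in $t$. Then $(\Delta_\theta+\varkappa(k+i\xi))\hat\Phi=\hat f$ and $Q(\Phi)=\int Q_\xi(\hat\Phi(\xi))\,d\xi$, where
\[
Q_\xi(\Theta)=\int_{\mathbb S^+}|\nabla\Theta|^2+(\xi^2-\varkappa(k))|\Theta|^2 .
\]
In Section \ref{ss:symbol} we prove the following fact, in which no boundary condition is imposed.
\begin{equation}\label{e:pos}
\parbox{0.85\textwidth}{If $\Theta\in W^{1,2}(\mathbb S^+)$ solves $(\Delta_\theta+\varkappa(k+i\xi))\Theta=0$, then $Q_\xi(\Theta)\ge0$. Equality holds only if $\Theta=0$, or if $\xi=0$ and $|y|^k\Theta$ is a polynomial.}
\end{equation}
We claim that
\begin{equation}\label{e:coer}
c(\xi)\|\hat\Phi\|_{L^2}^2\le Q_\xi(\hat\Phi)+C\|\hat f\|_{L^2}\big(\|\hat\Phi\|_{W^{1,2}}+\|\hat f\|_{L^2}\big),
\end{equation}
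where $0\le c(\xi)\le1$ and $c$ is bounded below outside each neighborhood of $0$. This is clear for $\xi^2\ge\varkappa(k)+1$. For smaller $\xi$, extend $\hat f$ to the whole sphere, with comparable norm, so that it is orthogonal to the spherical harmonics of degree $k$. Solving on the sphere, we write $\hat\Phi=\Theta+R$ with $\Theta$ as in \eqref{e:pos} and $\|R\|_{W^{1,2}}\le C\|\hat f\|_{L^2}$. By \eqref{e:pos} and Rellich's theorem, $Q_\xi(\Theta)\ge c(\xi)\|\Theta\|_{L^2}^2$ locally uniformly in $\xi\ne0$. The claim follows.

Let $\chi(t)=\chi_0(t/L)$, where $\chi_0$ is a fixed cutoff equal to $1$ near $0$, and let $L\to\infty$. Put
\[
\gamma=\limsup_{|t|\to\infty}\|V\|_{W^{1,2}([t,t+1]\times\mathbb S^+)}.
\]
The right side of \eqref{e:Q} is at most $C\gamma^2+o(1)$. Also $\|f\|_{L^2}\le CL^{-1/2}(\gamma+o(1))$ and $\|\Phi\|_{W^{1,2}}\le CL^{1/2}$. Let $\varphi(t)$ be a Schwartz function whose Fourier transform vanishes near $0$. Integrating \eqref{e:coer} and using Fatou's lemma gives
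\begin{equation}\label{e:conv}
\|\varphi*V\|^2_{L^2(\R\times\mathbb S^+)}\le C_\varphi\gamma<\infty .
\end{equation}
So any limit of translates of $V$ as $t\to\pm\infty$ is annihilated by all such $\varphi$. Being bounded, it is a function $\Theta$ of $\theta$ alone. It satisfies \eqref{e:Q}, so $Q_0(\Theta)\le0$, and \eqref{e:pos} shows that $|y|^k\Theta$ is a polynomial.

If all these limits vanish, then $\gamma=0$ by the Caccioppoli inequality. Then \eqref{e:conv} shows that $V$ is independent of $t$, so $V=0$.
\end{proof}

We now divide the possible frequencies into finitely many intervals. Let $\Lambda\ge2$ be an integer. By (F2) we can fix $0<\eta<\min(\alpha,1/4)$ such that $\mathcal A\cap[k-\eta,k+\eta]=\{k\}$ for $1\le k\le\Lambda$. List the numbers $k\pm\eta$ larger than $1$ as
\[
\nu_1=\Lambda+\eta>\nu_2>\dots>\nu_J=1+\eta .
\]
None of them is in $\mathcal A$. For $j<J$ let $I_j=(\nu_{j+1},\nu_j)$. Put $\mu_j=k$ if $I_j=(k+\eta,k+1-\eta)$, and $\mu_j=k-\frac12$ if $I_j=(k-\eta,k+\eta)$. In both cases
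\begin{equation}\label{e:mu}
\nu_j-1<\mu_j<\nu_{j+1}.
\end{equation}
A profile $w$ is of \emph{type $j$} if $\cN(w,0)$ and $\cN(w,\infty)$ lie in $I_j$.

\begin{proposition}\label{p:liouville}
Let $w$ be of type $j$ and $\mu\in\{\mu_j,\mu_j-1\}$. Let $D\in\cK$ satisfy $\|D\|_s\le Cs^\mu$ for all $s>0$. Suppose that one of the following holds:
\begin{enumerate}[(a)]
\item on the thin space, $D=0$ where $\partial_nw<0$, and $\partial_nD=0$ where $w>0$;
\item for some $\tau>0$, $\tilde w=w-\tau D$ solves \eqref{e:sig} and $\|\tilde w\|_s\le Cs^{\nu_{j+1}}$ for $s\le1$.
\end{enumerate}
Then $D=0$.
\end{proposition}

\begin{proof}
Suppose first that $I_j$ contains an integer $k$. Then $w$ is homogeneous of degree $k$, and $\mu$ is not an integer. In case (b), $\tilde w$ has frequency $k$ at infinity and at least $k$ at $0$. So $D$ is homogeneous of degree $k>\mu$, and vanishes. In case (a) we use (F3). If $k$ is odd, then $D=0$ almost everywhere on $\R^m$. If $k$ is even, then $\partial_nD=0$ outside a proper algebraic subset of $\R^m$, which has zero capacity in $\R^n$. Either way a reflection of $D$ is harmonic in $\R^n$, and the growth bound forces $D=0$.

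Otherwise $\mu$ is an integer, and we check the last hypothesis of Lemma \ref{l:liouville}. In case (b) the limits as $s\to0$ vanish, by \eqref{e:mu}. Let $P$ be any other limit, along a sequence $s_i$, and put $\tilde w=w$ in case (a). Along a subsequence, $w(s_i\,\cdot)/\|w\|_{s_i}$ and $\tilde w(s_i\,\cdot)/\|w\|_{s_i}$ converge in $C^1_\loc$ to the same homogeneous profile $W$. Its degree is not an integer, so no reflection of $W$ is harmonic. Hence $\{W>0\}$ and $\{\partial_nW<0\}$ are nonempty open subsets of $\R^m$.

Now $\partial_nD=0$ where $w,\tilde w>0$, and $D=0$ where $\partial_nw,\partial_n\tilde w<0$. So $\partial_nP$ vanishes on the first of these open sets, and $P$ vanishes on the second. As $P$ is a harmonic polynomial, $P=0$.
\end{proof}

To a profile $W$ we attach the following linear subspaces of $\R^m$. They will contain all secant directions of the pieces of our covering.
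\begin{align*}
V_j^0(W)&=\{e:\ \|\partial_eW\|_s=O(s^{\mu_j})\text{ as }s\to0\},\\
V_j^\infty(W)&=\{e:\ \|\partial_eW\|_s=O(s^{\mu_j-1})\text{ as }s\to\infty\},\\
V_j^*(W)&=\operatorname{span}\{z:\ \cN(W,z)\ge\nu_{j+1}\}.
\end{align*}

\begin{lemma}\label{l:proper}
Suppose that $\cN(W,0)>1$. If $\cN(W,0)\le\nu_j$, then $V^0_j(W)\ne\R^m$. If $\cN(W,\infty)\in I_j$, then $V_j^\infty(W)\ne\R^m$ and $V_j^*(W)\ne\R^m$.
\end{lemma}

\begin{proof}
Suppose that $V_j^0$ or $V_j^\infty$ is all of $\R^m$. By \eqref{e:mu}, the normalized limits of $W$ at $0$, respectively at infinity, do not depend on $x$. They are then affine, although their degree exceeds $1$.

Next, let $\cN(W,\infty)\in I_j$, and let $z_1,z_2$ have frequency at least $\nu_{j+1}$. We claim that $W$ is invariant in the direction $z_1-z_2$. If $I_j$ contains an integer, this holds because $W$ is homogeneous about both points. Otherwise, $D=W(z_1+\cdot)-W(z_2+\cdot)\in\cK$ satisfies $\|D\|_s\le C\min(s^{\nu_{j+1}},s^{\nu_j-1})$. By \eqref{e:mu} and Lemma \ref{l:liouville}, $D=0$, so $W$ is periodic. Its derivative $\phi$ in the direction $z_1-z_2$ lies in $\cK$ and has mean zero on each period. The Poincar\'e and Caccioppoli inequalities give $\int_{B_R^+}\phi^2\le CR^{-2}\int_{B_{4R}^+}\phi^2$ for large $R$. Polynomial growth then forces $\phi=0$.

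If $V_j^*=\R^m$, it follows that $W$ is invariant along an affine hyperplane of $\R^m$ that consists of such points and misses $0$. So $W$ is a two-dimensional profile. It is homogeneous about that hyperplane, by (F4), since $I_j$ contains only one point of $\frac12\mathbb Z$. Then $\nabla W(0)\ne0$, contrary to $\cN(W,0)>1$.
\end{proof}

\section{Transition Scales and Necks}\label{s:necks}

For the rest of the paper, $v$ is as in Theorem \ref{t:cover}. By \eqref{e:cacc1} there is an integer $\Lambda\ge2$ such that $\limsup_{r\to0}r^{-\Lambda}E(0,r)=\infty$ for every choice of $M$. We take $M=\Lambda+1$ and keep the notation $\nu_j,I_j,\mu_j$. For sequences, $a_i\ll b_i$ means $a_i/b_i\to0$, and $a_i\simeq b_i$ means that the ratio is bounded above and below.

Given $A>1$, we say that a function $\Theta\ge0$ satisfies the \emph{$A$-maximum principle} on an interval if, whenever $s_-$ and $s_+\ge As_->0$ lie in that interval,
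\[
\sup_{[s_-,s_+]}\Theta=\sup_{[s_-,As_-]\cup[s_+/A,s_+]}\Theta .
\]

\begin{lemma}\label{l:doubling}
There are $r_1,C>0$ such that, for $x\in S\cap B_{r_1/2}$, the functions $\Theta_j(r)=r^{-\nu_j}E(x,r)$ satisfy
\[
0<\Theta_1(r')\le C\Theta_1(r),\qquad\Theta_j(r')\le C\max\{\Theta_j(r),\Theta_j(r'')\}\qquad\text{for }0<r\le r'\le r''\le r_1 .
\]
\end{lemma}

\begin{proof}
There are $A$ and $r_2$ such that each $\Theta_j$ satisfies the $A$-maximum principle on $(0,r_2]$, for all $x\in S\cap B_{r_2}$. Otherwise we find $x_i\to0$ in $S$ and $s_i\to0$ with $\Theta_j(ss_i)\le2\Theta_j(s_i)\neq0$ for $1/i\le s\le i$. Lemma \ref{l:blow} then gives a profile with $\|w\|_s\le2s^{\nu_j}$ for all $s$. By (F1) it is homogeneous of degree $\nu_j\notin\mathcal A$, a contradiction.

The supremum of $\Theta_1$ on $[r_2/A,r_2]$ is bounded independently of $x$. Also $E(x,r)\ge cE(0,r/2)$ for $|x|\le r/2$. By the choice of $\Lambda$, there is $r_1<r_2/A$ such that $\Theta_1(r_1)$ exceeds this supremum for all $x\in S\cap B_{r_1/2}$. For $r\le r_1$, the maximum principle on $[r/A,r_2]$ gives $0<\sup_{[r/A,r_2]}\Theta_1\le C\Theta_1(r)$. This is the first inequality. It shows that $E(x,\cdot)$ takes comparable values at comparable scales, so the second follows from the maximum principle.
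\end{proof}

Thus, whenever $x_i\to0$ in $S$ and $s_i\to0$, Lemma \ref{l:blow} applies to $v(x_i+s_i\,\cdot)/s_i$. We call the resulting profile a \emph{blow-up at $(x_i,s_i)$}.

For large $i$ let $R_i=2^{-i}$ and $S_i=S\cap B_{R_i^2}$. We attach to each $x\in S_i$ its \emph{transition scales} $\rho_j(x)$, which also depend on $i$. Put $\rho_1(x)=R_i$. For $j\ge2$, put $\rho_j(x)=0$ if $\inf_{(0,R_i]}\Theta_j=0$. Otherwise let $\rho_j(x)\le R_i$ be a power of $2$ at which $\Theta_j$ is at most $C$ times this infimum. By Lemma \ref{l:doubling},
\begin{align}
E(x,s)&\le C(s/s')^{\nu_j}E(x,s')&&\text{for }\rho_j(x)\le s\le s'\le R_i,\ j\ge2,\label{e:above}\\
E(x,s)&\ge C^{-1}(s/s')^{\nu_j}E(x,s')&&\text{for }0<s\le s'\le\rho_j(x),\ j\ge1.\label{e:below}
\end{align}
At a point $x\in S$ we have $\nabla g=0$ and $a_n(\nabla v)_\pm=0$. So $v$ has the same affine Taylor polynomial on both sides, and it is of the form $h[q]$. Hence $E(x,r)\le Cr^{1+\alpha}$ and $\rho_J(x)=0$. It follows that blow-ups at scales $s_i\le R_i$ have all their frequencies $\cN(w,0),\cN(w,\infty)$ in $(\nu_J,\nu_1)$. If $\rho_{j+1}(x_i)\ll s_i\ll\rho_j(x_i)$, they are of type $j$.

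The main result of this section says that two points that share a neck are aligned in a direction determined by one of its two ends.

\begin{proposition}\label{p:neck}
Let $x_i,\tilde x_i\in S_i$ be distinct, with $r_i=|\tilde x_i-x_i|$ and $(\tilde x_i-x_i)/r_i\to e$. Write $\lo=\rho_{j+1}(x_i)$ and $\hi=\rho_j(x_i)$, and suppose that
\[
\rho_{j+1}(\tilde x_i)\le\lo\ll r_i\ll\hi .
\]
Suppose that the rescalings at $(x_i,\hi)$ converge to the blow-up $W^+$.
\begin{enumerate}[(a)]
\item If $\lo=0$ for all $i$, then $e\in V_j^0(W^+)$.
\item If $\lo>0$ and the rescalings at $(x_i,\lo)$ converge to $W^-$, then $e\in V_j^0(W^+)\cup V_j^\infty(W^-)$.
\end{enumerate}
\end{proposition}

We keep these assumptions in the rest of the section and often drop the index $i$. We will compare $v$ near $x$ with $v$ near a \emph{companion} $x'$. This is either $\tilde x$ or, if $\lo>0$, a point $x^\flat=x+(\tilde x-x)/\ell$, where the integers $\ell=\ell_i$ are so large that $r_i/\ell\ll\lo$. Near both $x$ and $x'$, and at all scales that occur below, $v$ is $\kappa$-flat with $i\kappa\to0$. By \eqref{e:above}, and since $E(x^\flat,s)\simeq E(x,s)$ for $s\ge\lo$, both companions satisfy
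\begin{equation}\label{e:comp}
E(x',s)\le C(s/s')^{\nu_{j+1}}E(x',s')\qquad\text{for }\lo\le s\le s'\le\hi .
\end{equation}

Let $q_s$ be a minimizer for $E(x,s)$. Put $Z(q,p)=(v-h[q])-\big(v(\cdot+x'-x)-h[q+p]\big)$, and define
\begin{equation}\label{e:D}
\cD_{x'}(s)=\inf\Big\{\|Z(q_s,p)\|_{x,s}+i\,|p|_{x,s}\,E(x,s)\ :\ p\in\cP,\ |q_s+p|_{x,s}\le\kappa_0\Big\}.
\end{equation}
The second term is there to dominate the error $|q-\tilde q||\nabla z|$ in \eqref{e:pair}. We have
\begin{equation}\label{e:Dbounds}
\begin{gathered}
E(x',s)\le E(x,s)+\cD_{x'}(s),\qquad\cD_{x'}(s)\le C\big(E(x,s)+E(x',s)\big),\\
\cD_{x'}(s)\le C|x'-x|\,s^{-1}E(x,s)\quad\text{if }|x'-x|\le s .
\end{gathered}
\end{equation}
For the second inequality, let $q_s+p$ be the translate of a minimizer for $E(x',s)$. For the third, take $q_s+p=q_s(\cdot+x'-x)$, so that $Z$ is a finite difference of $v-h[q_s]$, and use \eqref{e:cacc1}. In both cases the second term in \eqref{e:D} is negligible, because $i\kappa\to0$.

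\begin{lemma}\label{l:Dblow}
Let $\lo\le s_i\le\hi$ and $\eps_i=E(x_i,s_i)$, and suppose that the rescalings at $(x_i,s_i)$ converge to $w$.
\begin{enumerate}[(a)]
\item If $|x'-x|\ll s_i$, then $\dfrac{s_i\,\cD_{x'}(ss_i)}{|x'-x|\,\eps_i}\to\|\partial_ew\|_s$ for every $s>0$.
\item Let $\lo\ll s_i\ll\hi$, $0<d_i\ll s_i$ and $\mu\le\mu_j$. Suppose that $\limsup_i\cD_{x'}(ss_i)/d_i\le Cs^\mu$ for all $s\ge1$. Then, along a subsequence, there is $D\in\cK$ with $\cD_{x'}(ss_i)/d_i\to\|D\|_s$ for all $s>0$. Moreover \eqref{e:data} holds for the rescalings of $v$ at $(x,s_i)$ and $(x',s_i)$, normalized by $d_i/s_i$.
\item If, in addition, $d_i=\cD_{x'}(s_i)$, then $w$ and $D$ satisfy (a) or (b) of Proposition \ref{p:liouville}.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $x=0$ and $s_i=1$. Write $q=q_1$, $Z(p)=Z(q,p)$ and $\cD=\cD_{x'}$. For fixed $s$ we have $E(0,s)\simeq\eps_i$ and $q_s-q=O(\eps_i)$. By \eqref{e:CK}, $Z(q_s,p)-Z(p)=O(|p|\eps_i)$, which is $O(1/i)$ times the second term in \eqref{e:D}. So we may replace $q_s$ by $q$ in \eqref{e:D}, at the cost of a factor $1+o(1)$. Almost optimal polynomials have $|p|\to0$, since $\cD(s)\to0$. For such polynomials, $Z(p+p')-Z(p)=\hat p'+o(|p'|)$. Also $i\eps_i\to0$. Hence, if
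\begin{equation}\label{e:hyp}
i\,|p_i|\,\eps_i=o(d_i)\qquad\text{and}\qquad Z(p_i)/d_i\to Z\ \text{ in }L^2_\loc ,
\end{equation}
then almost optimal polynomials differ from $p_i$ by $O(d_i)$, and
\begin{equation}\label{e:lim}
\cD(s)/d_i\to\min_{p\in\cP}\|Z-\hat p\|_{0,s}.
\end{equation}

For (a), take $p_i=q(\cdot+x')-q$ and $d_i=|x'|\eps_i$. The convergence in Lemma \ref{l:blow} is strong in $W^{1,2}_\loc$. So \eqref{e:hyp} holds with $Z_{\rm e}=0$ and $Z_{\rm o}=-\partial_ew$.

For (b), let $p^s$ be almost optimal at scale $s\ge1$, and let $p_i=p^1$. Comparing on $B_1$ gives $p^s-p_i=O(d_i)$, so $Z(p_i)/d_i$ is bounded in $L^2_\loc$. The second term in \eqref{e:D} at scale $s$ gives
\[
\limsup_i\frac{i\,|p_i|\,\eps_i}{d_i}\le\frac{Cs^\mu}{\|w\|_s}\le Cs^{\mu-\nu_{j+1}},
\]
since $w$ is of type $j$. Let $s\to\infty$ and use \eqref{e:mu}. With Lemma \ref{l:lin} we obtain \eqref{e:hyp}. By \eqref{e:lim} and the growth bound, $Z_{\rm e}=\hat p$ for some $p\in\cP$. So (b) holds with $D=Z_{\rm o}$.

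For (c), suppose first that $d_i\gg\eps_i$. Then \eqref{e:Dbounds} gives $E(x',1)\ge cd_i$ and $\limsup_iE(x',s)/d_i\le Cs^\mu$. For large $s$ this contradicts \eqref{e:comp}. So we may assume that $d_i/\eps_i\to\tau\in[0,\infty)$. Put $z=v-h[q]$ and $\tilde z=z-Z(p_i)$. By the last part of Lemma \ref{l:lin}, $\tilde z/\eps_i$ converges strongly, and the odd part $\tilde w=w-\tau D$ of the limit solves \eqref{e:sig}. As in Lemma \ref{l:blow}, $\|\tilde w\|_s\le\liminf_iE(x',s)/\eps_i$. By \eqref{e:comp} this is at most $Cs^{\nu_{j+1}}$ for $s\le1$. If $\tau>0$, we have alternative (b).

Suppose that $\tau=0$. Then $g/\eps_i$ and $\tilde g/\eps_i$ both converge strongly to $w$ in $W^{1/2,2}_\loc$. Let $\zeta\in C_c^\infty(\R^m)$ be supported where $w>c>0$. The functions
\[
\zeta_i=\zeta\min\big(1,g/(c\eps_i)\big)\min\big(1,\tilde g/(c\eps_i)\big)
\]
converge to $\zeta$ in $W^{1/2,2}$, and $\sigma\zeta_i=\tilde\sigma\zeta_i=0$. By \eqref{e:data}, $\partial_nD=0$ where $w>0$. Next, $\sigma|g-\tilde g|=\sigma\tilde g$, so \eqref{e:cacc} gives
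\[
\int_{\R^m}\chi^2\,\frac\sigma{\eps_i}\,\frac{|g-\tilde g|}{d_i}\le C\,\frac{d_i}{\eps_i}\to0 .
\]
Here $\sigma/\eps_i\to-c_\lambda\partial_nw$ strongly in $W^{-1/2,2}_\loc$, and $|g-\tilde g|/d_i\rightharpoonup|D|$ in $W^{1/2,2}_\loc$. So $D=0$ where $\partial_nw<0$, and we have alternative (a).
\end{proof}

\begin{lemma}\label{l:maxD}
There is $A$ such that, for large $i$, for each companion and for $\mu\in\{\mu_j,\mu_j-1\}$, the function $s^{-\mu}\cD_{x'}(s)$ satisfies the $A$-maximum principle on $[\lo,\hi]$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, there are scales $\lo\ll s_i\ll\hi$ such that $d_i=\cD_{x'}(s_i)>0$ and $\limsup_i\cD_{x'}(ss_i)/d_i\le2s^\mu$ for all $s>0$. Lemma \ref{l:Dblow} gives $D\in\cK$ with $\|D\|_1=1$ and $\|D\|_s\le2s^\mu$. This contradicts Proposition \ref{p:liouville}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:neck}]
Write $\mu=\mu_j$, and suppose that $e\notin V_j^0(W^+)$.

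\emph{Step 1: differences decay slowly along the neck.} The quantity $s^{-\mu}\|\partial_eW^+\|_s$ is unbounded as $s\to0$. Use Lemma \ref{l:Dblow}(a) at scale $\hi$, and the last bound in \eqref{e:Dbounds}. We find a fixed $s_0<1/A$ such that, for large $i$, the value of $s^{-\mu}\cD_{x'}(s)$ at $s_0\hi$ exceeds its supremum on $[\hi/A,\hi]$. By Lemma \ref{l:maxD}, for each companion,
\begin{equation}\label{e:down}
0<\sup_{[s_-,\hi]}s^{-\mu}\cD_{x'}(s)=\sup_{[s_-,As_-]}s^{-\mu}\cD_{x'}(s)\qquad\text{for }\lo\le s_-\le s_0\hi,\ s_->0 .
\end{equation}
If $\lo=0$, fix $i$ and let $s_-\to0$. By \eqref{e:Dbounds}, \eqref{e:above} and \eqref{e:comp}, the right side is $O(s_-^{\nu_{j+1}-\mu})$. This tends to $0$, whereas the left side does not decrease. The contradiction proves (a).

Now let $\lo>0$ and put $\Xi=\lo^{-\mu}E(x,\lo)$. We claim that
\begin{equation}\label{e:upper}
\cD_{\tilde x}(s)\le C\,\Xi\,s^\mu\qquad\text{for }\lo\le s\le\hi .
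\end{equation}
By \eqref{e:down}, it suffices to bound $d=\sup_{[\lo,A\lo]}\cD_{\tilde x}$ by $CE(x,\lo)$. Suppose instead that $d\gg E(x,\lo)$. Then \eqref{e:Dbounds} gives $E(\tilde x,A\lo)\ge cd$. With \eqref{e:down}, it also gives $\limsup_iE(\tilde x,s\lo)/d\le Cs^\mu$ for $s\ge A$. For large $s$ this contradicts \eqref{e:comp}.

\emph{Step 2: the derivative is large in the neck.} Suppose also that $e\notin V_j^\infty(W^-)$. By Lemma \ref{l:Dblow}(a) at scale $\lo$, for fixed $s$,
\[
(s\lo)^{1-\mu}\cD_{x^\flat}(s\lo)=\frac{r_i}\ell\,\Xi\,\big(s^{1-\mu}\|\partial_eW^-\|_s+o(1)\big).
\]
The factor $s^{1-\mu}\|\partial_eW^-\|_s$ is unbounded as $s\to\infty$. By \eqref{e:Dbounds}, the left side is at most $C(r_i/\ell)\,\Xi$ for $1\le s\le A$. Apply Lemma \ref{l:maxD} with exponent $\mu-1$. There are numbers $C_i\to\infty$ such that
\begin{equation}\label{e:lower}
\sup_{[s_+/A,s_+]}s^{1-\mu}\cD_{x^\flat}(s)\ge C_i\,\frac{r_i}\ell\,\Xi\qquad\text{for }r_i\le s_+\le\hi .
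\end{equation}

\emph{Step 3: the difference is a sum of derivatives.} Choose $s_-$ with $r_i\ll s_-\ll\min(C_ir_i,\hi)$. Let $s_i\in[s_-,As_-]$ maximize $s^{-\mu}\cD_{x^\flat}(s)$ on this interval up to a factor $2$, and put $d_i=\cD_{x^\flat}(s_i)$. By \eqref{e:lower} and \eqref{e:Dbounds},
\[
\Xi\,s_i^\mu\ll\ell d_i\ll s_i .
\]
By \eqref{e:down}, Lemma \ref{l:Dblow}(b) applies to $x^\flat$ with the normalization $d_i$, and gives $D^\flat$ with $\|D^\flat\|_1=1$. By \eqref{e:upper}, it applies to $\tilde x$ with the normalization $\ell d_i$, and gives the limit $D=0$.

However, $g-g(\cdot+\tilde x-x)$ is the sum of $\ell$ translates of $g-g(\cdot+x^\flat-x)$, by vectors of length at most $r_i\ll s_i$. The same holds for $\sigma$. By \eqref{e:data}, $D$ and $D^\flat$ have the same Cauchy data. So $D^\flat=0$, a contradiction.
\end{proof}

\section{The Proof of Theorem \ref{t:cover}: Coloring the Branch Set}\label{s:color}

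Fix a sequence $\phi_l\in C_c^\infty(B_l')$ whose span is dense in $C_c^\infty(\R^m)$. For large $i$ we partition $S_i$ into finitely many \emph{colors}. For each $j$, the color of $x$ records whether $\rho=\rho_j(x)$ is zero. If it is not, the color also records:
\begin{enumerate}
\item the integer $\log_2\rho$ modulo $i$;
\item the position of $x/\rho$ in the torus $\R^m/i\mathbb Z^m$, up to an error $1/i$;
\item for $l\le i$, and up to an error $1/i$, the numbers
\[
\frac1{E(x,\rho)}\int\phi_l(\xi)\,g(x+\rho\xi)\,d\xi\qquad\text{and}\qquad\frac\rho{E(x,\rho)}\int\phi_l(\xi)\,\sigma(x+\rho\xi)\,d\xi .
\]
\end{enumerate}
The numbers in (3) are bounded in terms of $i$, by \eqref{e:cacc1} and Lemma \ref{l:doubling}. So finitely many colors suffice.

A subset of $\R^m$ whose secant directions miss an open subset of the sphere lies on a Lipschitz graph over a hyperplane. Suppose that Theorem \ref{t:cover} fails. Then for every large $i$ there is a color $\mathcal C_i\subset S_i$ whose secant directions are dense in the sphere.

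Pass to a subsequence so that, for each $j$, either $\rho_j=0$ on every $\mathcal C_i$, or $\rho_j>0$ on every $\mathcal C_i$. In the second case, arrange that the rescalings at $(x_i,\rho_j(x_i))$ converge to a blow-up $W_j$, for one choice of $x_i\in\mathcal C_i$. A profile is determined by its Cauchy data. So, by (3), the same limit is obtained for every choice of $x_i\in\mathcal C_i$.

Among the finitely many subspaces $V_j^0(W_j)$, $V_j^\infty(W_{j+1})$ and $V_j^*(W_{j+1})$, consider those that are proper. Choose a unit vector $e$ outside their union. Choose $x_i,\tilde x_i\in\mathcal C_i$ with $r_i=|\tilde x_i-x_i|>0$ and $(\tilde x_i-x_i)/r_i\to e$. Note that $r_i\ll R_i$. After passing to a further subsequence, all ratios between $r_i$ and the transition scales of the two points converge in $[0,\infty]$, and there is a blow-up $w$ at $(x_i,r_i)$.

Let $j$ be the index with $\cN(w,\infty)\in I_j$. By Lemma \ref{l:blow}, every blow-up at either point, at a scale comparable to $r_i$, has this same frequency at infinity. So, for both points, \eqref{e:above} gives $\rho_j\gg r_i$, and \eqref{e:below} gives $\rho_{j+1}\le Cr_i$. Exchanging the points, and $e$ with $-e$, we may assume that $\rho_{j+1}(\tilde x_i)\le\rho_{j+1}(x_i)$. There are three cases.

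\medskip\noindent{\bf Case 1:} $\rho_{j+1}(\tilde x_i)\simeq\rho_{j+1}(x_i)\simeq r_i$. By (1), the two scales are equal for large $i$. By (2), the vector $(\tilde x_i-x_i)/\rho_{j+1}(x_i)$ is within $C/i$ of the lattice $i\mathbb Z^m$. Its length is bounded above and below, so this is impossible.

\medskip\noindent{\bf Case 2:} $\rho_{j+1}(\tilde x_i)\ll\rho_{j+1}(x_i)\simeq r_i$. Then $\cN(W_{j+1},\infty)\in I_j$, so $V_j^*(W_{j+1})$ is proper by Lemma \ref{l:proper}. The vectors $(\tilde x_i-x_i)/\rho_{j+1}(x_i)$ converge to a nonzero multiple $z$ of $e$. By \eqref{e:above} at $\tilde x_i$ and Lemma \ref{l:blow}, $\cN(W_{j+1},z)\ge\nu_{j+1}$. So $e\in V_j^*(W_{j+1})$, contrary to its choice.

\medskip\noindent{\bf Case 3:} $\rho_{j+1}(x_i)\ll r_i$. By \eqref{e:below}, $\cN(W_j,0)\le\nu_j$. If $\rho_{j+1}(x_i)>0$, then \eqref{e:above} and \eqref{e:below} give $\cN(W_{j+1},\infty)\in I_j$. By Lemma \ref{l:proper}, the subspaces in Proposition \ref{p:neck} are proper. That proposition places $e$ in one of them, contrary to its choice.

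\medskip
This proves Theorem \ref{t:cover}, and with it Theorems \ref{t:main} and \ref{t:sig}.\qed

\section{Appendix}

\subsection{Proof of \texorpdfstring{\eqref{e:pos}}{the positivity statement}}\label{ss:symbol}
Let $Y_\ell$ be a spherical harmonic of degree $\ell$ on $\mathbb S^{m-1}$. The formula for the Fourier transform of homogeneous functions \cite[Chapter IV]{SW} gives, for $1-m<\operatorname{Re}z<0$,
\begin{equation}\label{e:symbol}
(-\Delta)^{1/2}\big(|x|^zY_\ell\big)=\mathfrak m_\ell(z)|x|^{z-1}Y_\ell,\qquad
\mathfrak m_\ell(z)=2\,G\Big(\frac{\ell-z}2\Big)\,G\Big(\frac{\ell+z+m-1}2\Big),
\end{equation}
where $G(\zeta)=\Gamma(\zeta+\frac12)/\Gamma(\zeta)$.

Expand $\Theta$ in spherical harmonics in the horizontal variables. The components are orthogonal for $Q_\xi$, so we may assume that $\Theta$ is $Y_\ell$ times a function of the latitude. That function is the solution of an ordinary differential equation that is regular at the pole. It is unique up to a factor and depends holomorphically on $z=k+i\xi$. By \eqref{e:symbol} and analytic continuation, $-\partial_n\Theta=\mathfrak m_\ell(z)\Theta$ on the equator, whenever $\mathfrak m_\ell(z)$ is finite. Hence
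\[
Q_\xi(\Theta)=\operatorname{Re}\mathfrak m_\ell(k+i\xi)\int_{\mathbb S^{m-1}}|\Theta|^2,
\]
and the integral vanishes only if $\Theta=0$.

Let $\operatorname{Im}\zeta>0$ and $\operatorname{Re}\zeta\in\frac12\mathbb Z$. By Euler's product,
\[
G(\zeta)=\lim_{L\to\infty}L^{1/2}\prod_{l=0}^L\frac{\zeta+l}{\zeta+l+\frac12}.
\]
So $\arg G(\zeta)$ is the total angle under which the intervals $[-l-\frac12,-l]$, $l\ge0$, are seen from $\zeta$. Reflection in the point $\operatorname{Re}\zeta$ exchanges the union of these intervals over all $l\in\mathbb Z$ with its complement. That union is therefore seen under the angle $\pi/2$, and $0<\arg G(\zeta)<\pi/2$.

If $\xi\ne0$, the two arguments of $G$ in \eqref{e:symbol} have real parts in $\frac12\mathbb Z$, because $k$ is an integer. They lie in opposite half planes. Hence $\operatorname{Re}\mathfrak m_\ell(k+i\xi)>0$. If $\xi=0$ and $\ell>k$, then $\mathfrak m_\ell(k)>0$. If $\xi=0$ and $\ell\le k$, the regular solution is a harmonic polynomial that is even or odd in $y_n$, and $Q_0(\Theta)=0$.\qed

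\subsection{Proof of Lemma \ref{l:test}}\label{ss:test}
In this proof $C$ and the implicit constants may depend on $\delta$, while $C_1$ and $L$ are dimensional. For $z\in\mathbb C^n$ we write $z^2=\sum z_l^2$.

\emph{Step 1: complexification.} The Lie norm on $\mathbb C^n$ is $\|\xi+i\xi'\|_{\rm Lie}=(|\xi|^2+|\xi'|^2+2|\xi\wedge\xi'|)^{1/2}$. For real orthonormal vectors $\theta,\theta'$ and complex $r,\beta$, the Lie norm of $r(\theta\cos\beta+\theta'\sin\beta)$ is $|r|\exp|\operatorname{Im}\beta|$. A harmonic function in $B_1$ extends holomorphically to the open unit ball of this norm \cite{Sic}, with bounds on compact subsets in terms of its $L^1$ norm.

The surface $\Sigma=\{H=0\}$ is parametrized by $X(x)=(x,\gamma(x))$, where $\gamma=h(\cdot,0)$. Put $b=\partial_tH$. By the implicit function theorem, $\nabla\gamma$, $b(X)-1$ and $\nabla b(X)$ are holomorphic on the convex set $\{x\in\mathbb C^m:\|x\|_{\rm Lie}\le1-\delta\}$. They are $O(\kappa)$ there, together with their derivatives.

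\emph{Step 2: the density.} Let $r_1=r_0/L$. There is a smooth radial function $\phi$, equal to $|x|^{-\mu}$ for $|x|\ge r_1$, with $|\nabla^l\phi|\le C_1^\mu r_1^{-\mu-l}$ for $l\le2$, and with
\[
\int_0^{r_1}\phi(r)r^{m-1+l}\,dr=\frac{r_1^{m+l-\mu}}{m+l-\mu}\qquad\text{for }0\le l\le2\mu .
\]
To construct it, scale to $r_1=1$ and cut off $r^{-\mu}$ below $1/2$. Then add a fixed nonnegative bump function in $(1/2,1)$ times a polynomial of degree at most $2\mu$. The bound follows because the coefficients of a polynomial of degree $l$ are at most $C_1^{l+1}$ times its $L^2$ norm on a fixed interval.

Let $r_0/2\le R\le1$, and let $k(r)$ be holomorphic on the disc $|r|\le R$. The Hadamard finite part of $\int_0^Rr^{m-1-\mu}k\,dr$ equals $-\frac12\oint r^{m-1-\mu}k\,dr$, taken once around $|r|=R$ starting from $R$. It differs from $\int_0^R\phi\,k\,r^{m-1}dr$ only through the Taylor coefficients of $k$ of order above $2\mu$. By Cauchy's estimates, if $L$ is large in terms of $C_1$, the difference is at most $2^{-\mu}R^{m-1-\mu}\oint|k||dr|$. In particular,
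\begin{equation}\label{e:hankel}
\Big|\int_0^R\phi(r)k(r)r^{m-1}\,dr\Big|\le R^{m-1-\mu}\oint_{|r|=R}|k(r)|\,|dr| .
\end{equation}
We apply this with $k(r)=\int_{\mathbb S^{m-1}}K(r\theta)\,d\theta$, for various functions $K$.

\emph{Step 3: the potential.} Let $Y=(x,y_n+h(y))$ be the point corresponding to $y$. Differentiating \eqref{e:a} gives
\[
Da(\nabla h)\nabla\zeta\cdot\nabla\zeta'\,dy=b^2\,\nabla_Y\zeta\cdot\nabla_Y\zeta'\,dY .
\]
Since $b$ is harmonic, $\dv(b^2\nabla\psi)=b\,\Delta(b\psi)$. Let $\mathcal G$ be the fundamental solution of $-\Delta$, and $\nu$ the upward normal to $\Sigma$. Define
\[
\psi(Y)=\frac1{b(Y)}\int_{X(B'_{1-2\delta})}\phi\,\big(b\,\partial_\nu\mathcal G(\cdot-Y)-\mathcal G(\cdot-Y)\,\partial_\nu b\big)\,d\mathcal H^m .
\]
The jump relations for layer potentials give $[b\psi]=\phi b$ and $[\partial_\nu(b\psi)]=\phi\,\partial_\nu b$. So $[\psi]=\phi$ and $[b^2\partial_\nu\psi]=0$, which is (i).

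For $|y|\le r_0$, (ii) follows from the $C^2$ bound on $\phi$. For $|y|\ge r_0$, split the integral at $R=(1-\delta)|y|$. The outer part contributes at most $C\mu^2R^{-\mu-1}$ to $|\psi|+|\nabla\psi|$, by the $C^1$ estimates for layer potentials at scale $|y|$. For complex $|r|\le R$ and real unit $\theta$, we have $|(r\theta-y)^2|\ge\delta^2|y|^2$ and $(X(r\theta)-Y)^2=(r\theta-y)^2+O(\kappa|y|^2)$. So the kernel is holomorphic in $r$, and \eqref{e:hankel} bounds the inner part by $CR^{-\mu-1}$. This gives (ii) for large $\mu$.

On the thin space, $a_n(\nabla h)=\frac12(1-(\nabla H)^2)\circ X$ is holomorphic and bounded. So \eqref{e:hankel} with $R=1-4\delta$ gives (iv).

\emph{Step 4: the flat case of (iii).} If $H=t$, then $\psi_\pm=\pm\phi/2$ and $T=T^0:=\frac12(-\Delta)^{1/2}(\phi\mathbf 1_{B'_{1-2\delta}})$. By analytic continuation, \eqref{e:symbol} holds away from the origin for the finite part of $|x|^{-\mu}$. Our choice of $\mu$ gives $\tan(\pi(m-1-\mu)/2)=-1$. So the reflection formula for $\Gamma$ yields $\mathfrak m_0(-\mu)=-(1+o(1))\mu$ as $\mu\to\infty$. Apply Step 2 with $R=(1-1/\mu)|x|$, and estimate the truncation directly. Both errors are exponentially small in $\mu$ relative to $|x|^{-\mu-1}$. Thus
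\[
T^0(x)=-\big(\tfrac12+o(1)\big)\mu|x|^{-\mu-1}\qquad\text{for }r_0\le|x|\le1-3\delta .
\]

\emph{Step 5: the general case of (iii).} Fix $x_0$ with $s=|x_0|\in[r_0,1-3\delta]$. It suffices to show that, at $x_0$,
\begin{equation}\label{e:goal}
|\psi_++\psi_-|\le C\kappa s^{-\mu}\qquad\text{and}\qquad|T-T^0|\le C\kappa\mu s^{-\mu-1}.
\end{equation}
Away from $x_0$, these two quantities are integrals of $\phi$ against kernels $K_1(x)$ and $K_2(x)$. The kernels are explicit in terms of the functions of Step 1 and of powers of $(X(x)-X(x_0))^2$. Consider complex $x$ with
\begin{equation}\label{e:cone}
\|x\|_{\rm Lie}\le1-\delta\qquad\text{and}\qquad|(x-x_0)^2|\ge c\,|x-x_0|^2 .
\end{equation}
There $(X(x)-X(x_0))^2=(x-x_0)^2(1+O(\kappa^2))$. Also, the normal components of $X(x)-X(x_0)$ at both points are $O(\kappa|x-x_0|^2)$. Hence
\begin{equation}\label{e:kernels}
|K_1(x)|\le C\kappa|x-x_0|^{1-m},\qquad|K_2(x)|\le C\kappa|x-x_0|^{-1-m}.
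\end{equation}

Split the integrals at $R=(1-1/\mu)s$. For $|x|\ge R$ we have $\phi\le Cs^{-\mu}$. In $B'_{s/(2\mu)}(x_0)$, the function $s^\mu\phi$ has bounded derivatives at the scale $s/\mu$. After a smooth cutoff to this ball, its contribution satisfies \eqref{e:goal}, because layer potentials of smooth densities depend in a Lipschitz way on $\gamma$ and $b$ in smooth norms. The rest of the region $|x|\ge R$ satisfies \eqref{e:goal} by integrating \eqref{e:kernels}.

For the region $|x|<R$ we use \eqref{e:hankel}, so we must continue the spherical averages $k_l(r)$ of $K_l$ to the disc $|r|<s$. They are even in $r$ and real for real $r$. So it suffices to continue them to the closed first quadrant of this disc. Parametrize the sphere of radius $r$ by
\[
x=r\big(\tfrac{x_0}s\cos\beta+\theta'\sin\beta\big),\qquad\theta'\perp x_0,\quad|\theta'|=1,\quad0\le\beta\le\pi,
\]
with measure $\sin^{m-2}\beta\,d\beta\,d\theta'$. For small $r$, Cauchy's theorem lets us replace $\beta$ by $\beta-i\delta\sin\beta$. On the new contour $\|x\|_{\rm Lie}\le1-\delta$, and
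\[
(x-x_0)^2=s^2\,(r/s-\zeta)(r/s-\zeta^{-1}),\qquad\zeta=\exp(i\beta+\delta\sin\beta).
\]
For $0<\beta<\pi$, the point $\zeta$ is outside the closed unit disc, and $\zeta^{-1}$ is in the open lower half plane. They leave $1$ with velocities $\pm(i+\delta)$, and both end at $-1$. Therefore, for $r/s$ in the closed first quadrant of the unit disc, both factors have modulus at least $c(\beta+|r/s-1|)$. Also $|x-x_0|\le Cs(\beta+|r/s-1|)$.

So \eqref{e:cone} holds on the new contour, which provides the continuation. Integrating \eqref{e:kernels} in $\beta$ gives, in the first quadrant,
\[
|k_1(r)|\le C\kappa s^{1-m}\log\frac4{|r/s-1|},\qquad|k_2(r)|\le C\kappa s^{-1-m}|r/s-1|^{-2}.
\]
Hence $\oint_{|r|=R}|k_1||dr|\le C\kappa s^{2-m}$ and $\oint_{|r|=R}|k_2||dr|\le C\kappa\mu s^{-m}$. Since $R^{-\mu}\le Cs^{-\mu}$, \eqref{e:hankel} gives \eqref{e:goal} for this region too. With Step 4, this proves (iii) for small $\kappa$ and large $\mu$.\qed

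\end{document}
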